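\documentclass[smallextended]{svjour3}
\smartqed
\usepackage{amsmath,amssymb,amscd,bm}
\usepackage[colorlinks]{hyperref}
\numberwithin{theorem}{section}
\numberwithin{lemma}{section}
\numberwithin{corollary}{section}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\bH}{\bm{H}}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Surface auxiliary space preconditioning and three-dimensional Hodge decomposition in nearly linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Hodge decomposition in nearly linear time}
\institute{}
\maketitle

\begin{abstract}
This work shows that on every shape-regular simplicial complex in $\R^3$, harmonic fields, Hodge decompositions and solutions of all Hodge--Laplace equations can be computed in a nearly linear number of operations. The cost is independent of the Betti numbers, the shape of the domain and its Poincar\'e constants, and it is polylogarithmic in the mesh grading. Both finite element and combinatorial inner products are covered. The algorithm uses an auxiliary space of scalar functions on the two sides of the triangles, coupled to multiscale polynomial vector fields. We also prove that the same result on closed hypersurfaces in $\R^4$ would solve general dense linear systems in nearly quadratic time.
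\end{abstract}

\section{Introduction}
The cost of solving a scalar elliptic problem need not depend on the geometry of the mesh, because every weighted graph Laplacian can be inverted in nearly linear time \cite{ST,KS}. For the other spaces of the de Rham complex, the standard tool is the Hiptmair--Xu (HX) preconditioner \cite{HX}, which reduces H(curl) and H(div) problems to a few scalar Laplacians. Li \cite{Li} carried this reduction to closed surfaces, described its extension to hypersurfaces in $\R^4$, and used it to compute harmonic vector fields with a mesh-independent number of iterations.

These estimates concern the refinement of one fixed domain. Their constants come from regular decompositions and from Gaffney and Poincar\'e inequalities. They give no control when the complexity of the domain grows with the mesh, as for a porous medium or a tomographic image, whose first Betti number $b_1$ may be proportional to the number $N$ of simplices. See \cite{BDNT} for a discussion of HX preconditioning on domains with many holes. The underlying question is whether harmonic fields and Hodge Laplacians can be handled at the cost of a scalar Laplacian on \emph{every} mesh.

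On a closed orientable surface this follows by passing to the dual graph. In three dimensions, to the best of our knowledge, the question has remained open. Cohen et al.\ \cite{CFMNPW} gave a nearly linear solver for the combinatorial 1-Laplacian of a complex in $\R^3$ with a known collapsing sequence. It was extended to subcomplexes with $b_1=0$ in \cite{BMNW}. Black and Nayyeri \cite{BN} treated all subcomplexes at the price of a factor $b_1^3$, and they record Hodge decomposition in nearly linear time as an open question. Ding and Zhang \cite{DZ} removed the dependence on $b_1$ for shape-regular complexes that admit a suitable division into regions, with cost $O(N^{8/5}\log(N/\varepsilon))$. Nested dissection applies to all shape-regular complexes \cite{MTTV}. It costs $O(N^2)$, or about $N^{2\omega/3}\geq N^{4/3}$ if $\omega$ is the exponent of matrix multiplication.

We answer the question for all shape-regular complexes in $\R^3$. Theorem \ref{main} computes the Hodge decomposition and solves the Hodge--Laplace equations with accuracy $\varepsilon$ in
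\[
N\log^{O(1)}\!\Big(\frac{Nh_{\max}}{\varepsilon h_{\min}}\Big)
\]
operations, where $h_{\max}$ and $h_{\min}$ are the extreme mesh sizes. It needs no collapsing sequence, surrounding mesh, division into regions or bound on $b_1$. Theorem \ref{hard} shows that an analogue on hypersurfaces in $\R^4$ would solve dense $n\times n$ systems in $n^2\log^{O(1)}n$ operations.

The proof has two parts. First we write a 2-chain as the jump of a scalar potential on the two sides of the triangles. By the Biot--Savart law, the surface gradient of this potential has a stable multiscale splitting whose constants do not involve the domain. The resulting auxiliary problem is a graph Laplacian coupled to low-rank blocks. We then solve it by a W-cycle. Blocks of norm $\sigma$ are visited about $\sigma$ times, and the graph they see is compressed to about $N/\sigma$ edges, so that every level has nearly linear cost.

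Several ingredients come from earlier work. The use of non-tangential Cartesian fields on a surface follows \cite{Li}. Two-sided meshes and jumps are used for boundary elements on screens \cite{CGHU}, and linking integrals are used for cohomology bases in \cite{ABGV}. Our far-field expansion is that of the fast multipole method \cite{GR}, and our separator count is in the spirit of \cite{MTTV}. Sparse approximations within nested dissection appear in \cite{KPSZ,DGG,DZ}. The polynomial recursion is an algebraic multilevel iteration \cite{AV}, and evaluating different terms at different rates resembles gradient sliding \cite{Lan}. The result is a complexity bound for a randomized algorithm in exact real arithmetic. We have not optimized the logarithms, and we make no claim about practical performance.

\subsection{Notation}
The Euclidean norm is $|\bullet|$. For a matrix $A$, we write $R(A)$ for its range, $A^+$ for its pseudoinverse and $\|A\|$ for its spectral norm. If $A$ is symmetric positive semidefinite (PSD), we set $A[v]:=v^\top Av$. The relation $A\approx_\delta A'$ means $e^{-\delta}A\leq A'\leq e^{\delta}A$. A PSD matrix $Y$ is a \emph{$\kappa$-preconditioner} for $A$ if
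\[
\kappa^{-1}A^+[r]\leq Y[r]\leq\kappa A^+[r],\quad\forall r\in R(A).
\]
We use a semidefinite form of the lemma in \cite{Nep}.

\begin{lemma}[Fictitious space lemma]\label{FSP}
Let $A$, $\bar A$ be PSD and let $\pi$ be linear. Assume that $A[\pi\bar v]\leq c\bar A[\bar v]$ for all $\bar v$, and that each $v$ equals $\pi\bar v$ for some $\bar v$ with $\bar A[\bar v]\leq cA[v]$. If $Y$ is a $\kappa$-preconditioner for $\bar A$, then $\pi Y\pi^\top$ is a $c\kappa$-preconditioner for $A$.
\end{lemma}
Indeed, $\pi$ maps $\ker\bar A$ into $\ker A$, so $\pi^\top R(A)\subset R(\bar A)$. Both bounds then follow from $A^+[r]=\sup_{A[v]\neq0}(r^\top v)^2/A[v]$.

The next lemma collects the two algorithmic results that we import. They are applied to each connected component of a graph.

\begin{lemma}[Graph Laplacians]\label{lap}
Let $L$ be the Laplacian of a multigraph with $m$ edges and arbitrary positive weights. For $0<\xi,\delta\leq1/2$, each of the following succeeds with probability at least $1-\xi$.
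\begin{itemize}
\item[(a)] {\rm(\cite{KS} and Richardson iteration)} After $m\log^{O(1)}(m/\xi)$ operations, for every $0<\eta\leq1/2$ one can apply a symmetric matrix $Z$ with $(1-\eta)L^+\leq Z\leq L^+$ in $m\log^{O(1)}(m/\xi)\log(1/\eta)$ operations.
\item[(b)] {\rm(\cite[Theorem 2.3]{DKPRS})} Let $\Gamma$ be a vertex set and $L_\Gamma[q]:=\min\{L[p]:p|_\Gamma=q\}$. A graph Laplacian $L'\approx_\delta L_\Gamma$ with $O(|\Gamma|\delta^{-2}\log(m/\xi))$ edges can be computed in $m\delta^{-2}\log^{O(1)}(m/\xi)$ operations.
\end{itemize}
\end{lemma}

Section \ref{secdeRham} describes the complexes, states the main theorem and introduces the two-sided surface. Section \ref{secBS} constructs potentials on this surface. The preconditioner is built in Section \ref{secprec} and applied to harmonic fields in Section \ref{secharm}. Section \ref{sechyper} treats hypersurfaces in $\R^4$.

\section{Discrete de Rham complex}\label{secdeRham}
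Let $\cK$ be a connected simplicial complex with $N\geq3$ oriented simplices, linearly embedded in $\R^3$. A disconnected complex is treated one component at a time. The cochains of $\cK$ form the complex
\[
\begin{CD}C^0@>d_0>>C^1@>d_1>>C^2@>d_2>>C^3.\end{CD}
\]
We identify chains and cochains with coefficient vectors and write $\partial=d_1^\top$.

\subsection{Meshes and inner products}
Each $C^k$ carries an inner product with matrix $M_k$, and each edge $e$ has a size $h_e$. We fix $\rho\geq1$ and consider three settings.
\begin{itemize}
\item[(S1)] $\cK$ is a subcomplex of a tetrahedral complex $\cT$ in $\R^3$ in which the diameter of each tetrahedron is at most $\rho$ times its inradius. The size $h_e$ is the length of $e$, and $M_k$ is diagonal with entries in $[\rho^{-1},\rho]$.
\item[(S2)] $\cK=\cT$ and $h_e$ are as in (S1), and the tetrahedra containing any given vertex are connected through common faces. The $M_k$ are the $L^2$ mass matrices of the lowest-order nodal, edge, face and volume elements \cite{AFW}.
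\item[(S3)] All simplices have diameter at most $h$, and each ball of radius $h$ meets at most $\rho$ of them. We set $h_e=h$, and $M_k$ is as in (S1).
\end{itemize}
Setting (S1) contains the embedded complexes of \cite{DZ} and allows non-manifold and lower-dimensional parts. The algorithm does not need to know $\cT$. Setting (S2) contains every shape-regular mesh of every Lipschitz polyhedron, with natural boundary conditions. Setting (S3) allows arbitrarily flat simplices.

We set $\vartheta=1$ in (S2) and $\vartheta=0$ otherwise, rescale so that $h_{\min}:=\min_eh_e=1$, and define
\[
\Lambda:=\log_2(Nh_{\max}/h_{\min}).
\]
Constants in $\lesssim$, $\simeq$ and $O(\bullet)$ depend only on $\rho$. The symbol $\tO$ also hides an absolute power of $\Lambda$. In all three settings $M_k\simeq\diag(M_k)$ and $M_1\simeq\diag(h_e^\vartheta)$.

Let $d_k^*$ be the adjoint of $d_k$, and let $\Delta_k=d_{k-1}d_{k-1}^*+d_k^*d_k$ be the Hodge Laplacian, with $d_{-1}=0$ and $d_3=0$. Its kernel $\mathcal H^k$ is the space of discrete harmonic fields, and
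\begin{equation}\label{hodge}
C^k=R(d_{k-1})\oplus\mathcal H^k\oplus R(d_k^*)
\end{equation}
is the Hodge decomposition. In the next theorem, norms, orthogonality and $\Delta_k^+$ refer to $M_k$.

\begin{theorem}\label{main}
Assume (S1), (S2) or (S3). After a randomized setup that takes $\tO(N)$ operations and succeeds with probability at least $1-1/N$, one can do the following for all $0\leq k\leq3$, $g\in C^k$ and $0<\varepsilon\leq1/2$.
\begin{itemize}
\item[(a)] Compute the three components of $g$ in \eqref{hodge} with error at most $\varepsilon\|g\|$.
\item[(b)] If $g\perp\mathcal H^k$, compute $u$ with $\|u-\Delta_k^+g\|\leq\varepsilon\|\Delta_k^+g\|$.
\end{itemize}
Each task takes $\tO(N\log(1/\varepsilon))$ operations in (S1) and (S3), and $\tO(N\log^2(1/\varepsilon))$ operations in (S2).
\end{theorem}

We record two geometric facts. First, each edge lies in $O(1)$ triangles, and $\operatorname{diam}f\lesssim h_e\simeq h_{e'}$ for any edges $e,e'$ of a triangle $f$. Second, for every ball $\mathbb B$ of radius $O(\ell)$,
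\begin{equation}\label{pack}
\sum_{e\cap\mathbb B\neq\emptyset}\min(1,h_e/\ell)^3\lesssim1.
\end{equation}
This is immediate in (S3). Otherwise, shrink a tetrahedron containing $e$ towards a point of $e\cap\mathbb B$ by the factor $\min(1,\ell/h_e)$. The result has volume $\gtrsim\min(h_e,\ell)^3$ and lies within distance $O(\ell)$ of $\mathbb B$. Each tetrahedron is used at most six times, and \eqref{pack} follows.

\subsection{The two-sided surface}
We may assume that $\cK$ has triangles, since otherwise $d_1=0$. Let $\cE$ be the set of edges that lie in a triangle. Let $m_e$ be the midpoint of $e$ and $x_f$ the barycenter of $f$.

Each triangle $f$ has two \emph{sides} $f^+$ and $f^-$, where the normal given by the orientation points towards $f^+$. The triangles at an edge $e\in\cE$ cut a small ball about $m_e$ into \emph{wedges}, one for each triangle. When we turn about $e$ by the right-hand rule, a wedge $w$ leads from a side $s$ of a triangle $f$ to a side $s'$ of the next triangle $f'$, possibly with $f'=f$. We write $e(w)=e$ and associate with $w$ the path
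\[
\pi_w:=[x_f,m_e]+[m_e,x_{f'}].
\]
The sides and wedges are the vertices and edges of a 3-regular multigraph $\Sigma$. It is the dual graph of the closed surface obtained by gluing the sides along the wedges.

For a function $p$ on the sides, define its surface gradient and its jump by
\[
(Gp)_w:=p_{s'}-p_s,\qquad(Dp)_f:=p_{f^+}-p_{f^-}.
\]
A turn about $e$ crosses $f$ from $f^-$ to $f^+$ exactly when $e$ occurs positively in $\partial f$. The increments of $p$ over a full turn add up to zero, so
\begin{equation}\label{circ}
(\partial Dp)_e=-\sum_{e(w)=e}(Gp)_w.
\end{equation}
For a 1-chain $j$ and a function $z$ on the wedges we use the norms
\[
\|j\|_*^2:=\sum_eh_e^{-\vartheta}j_e^2,\qquad\|z\|_*^2:=\sum_wh_{e(w)}^{-\vartheta}z_w^2.
\]

\section{Solid angles and Biot--Savart fields}\label{secBS}
For an oriented triangle $T$ with unit normal $\bm\nu$ and an oriented segment $\gamma$, let
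\[
\Omega_T(x):=\frac1{4\pi}\int_T\frac{\bm\nu\cdot(x-x')}{|x-x'|^3}\,dS(x'),\qquad
\bH_\gamma(x):=\frac1{4\pi}\int_\gamma\frac{dx'\times(x-x')}{|x-x'|^3}.
\]
Both are extended linearly to formal combinations of triangles and segments. Classically, $|\Omega_T|\leq1/2$, the one-sided limits of $\Omega_T$ on the interior of $T$ are $\pm1/2$, and
\begin{equation}\label{grad}
\nabla\Omega_T=-\bH_{\partial T}\quad\text{in }\R^3\setminus T.
\end{equation}
For any two segments $I$, $I'$ with unit tangents $\bm t$, $\bm t'$ we have
\begin{equation}\label{gauss}
\frac1{4\pi}\int_I\int_{I'}\frac{|\bm t\cdot(\bm t'\times(x-x'))|}{|x-x'|^3}\leq\frac12.
\end{equation}
For coplanar segments the integrand vanishes almost everywhere. Otherwise it is the Jacobian of $(x,x')\mapsto(x-x')/|x-x'|$, which maps $I\times I'$ injectively into a hemisphere. Hence all line integrals below converge absolutely, however close the segments are.

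\subsection{Displaced currents}
A long edge may have many much smaller simplices close to it. We therefore move its current into the adjacent tetrahedra. This step is used only in the analysis.

\begin{lemma}\label{displace}
For each $e\in\cE$ there are a subcomplex $\omega_e\ni e$ of $\cT$ (of $\cK$ in (S3)), a sum $\gamma_e$ of $O(1)$ oriented segments of length $O(h_e)$ in $\omega_e$, and a sum $T_e$ of $O(1)$ oriented triangles in $\omega_e$, with the following properties.
\begin{itemize}
\item[(i)] $\omega_e$ has $O(1)$ edges, all of size $\simeq h_e$, and each edge belongs to $O(1)$ of the $\omega_e$.
\item[(ii)] Every 1-cycle $j$ supported in $\cE$ satisfies $j=\sum_ej_e\gamma_e+\sum_ej_e\partial T_e$.
\item[(iii)] If $\ell\geq1$ and $x\in\gamma_e$ is within distance $\ell$ of the midpoint of some edge of $\cK$, then $x$ is within distance $O(\ell)$ of an endpoint of $e$. In (S2), also $h_e\lesssim\ell$.
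\end{itemize}
\end{lemma}
\begin{proof}
In (S3), take $\omega_e=\gamma_e=e$ and $T_e=0$. Otherwise write $e=[v,v']$ and choose a tetrahedron $\tau_e\in\cT$ containing $e$, with barycenter $c_e$.

In (S1), take $\omega_e=\tau_e$, $\gamma_e=[v,c_e]-[v',c_e]$ and $T_e=[v,v',c_e]$. Then $e=\gamma_e+\partial T_e$, and (i) follows from shape regularity. For $x\in[v,c_e]$, the tetrahedron $\tau_e$ contains a ball about $x$ of radius $\gtrsim|x-v|$, and likewise for $v'$. No edge meets the interior of $\tau_e$, so (iii) holds.

In (S2), let $\omega_e$ consist of the tetrahedra containing $v$ or $v'$. There are $O(1)$ of them and they are connected through faces, which gives (i). For each vertex $v$, fix the barycenter $c_v$ of one tetrahedron at $v$. Join $c_v$ to $c_e$ by a simple polygonal path $\zeta_{v,e}$ that passes alternately through barycenters of tetrahedra at $v$ and of their common faces. The cone $v*\zeta_{v,e}$ has boundary $\zeta_{v,e}-[v,c_e]+[v,c_v]$. With
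\[
\gamma_e:=\zeta_{v,e}-\zeta_{v',e},\qquad T_e:=[v,v',c_e]-v*\zeta_{v,e}+v'*\zeta_{v',e},
\]
we obtain $e=\gamma_e+\partial T_e+[v,c_v]-[v',c_{v'}]$. The last two terms cancel in a cycle, which proves (ii). Each point of $\gamma_e$ is the center of a ball of radius $\gtrsim h_e$ that lies in one tetrahedron or two adjacent ones and misses their edges. This ball misses all edges of $\cT$, and (iii) follows.
\qed\end{proof}

\subsection{Surface potentials}
\begin{lemma}\label{potential}
Let $y$ be a 2-chain, $j=\partial y$ and $\gamma=\sum_ej_e\gamma_e$. There is a function $p$ on the sides such that
\[
Dp=y,\qquad(Gp)_w=z^0_w-\int_{\pi_w}\bH_\gamma\cdot dx,\qquad\|z^0\|_*\lesssim\|j\|_*.
\]
\end{lemma}
\begin{proof}
Let $p^0_{f^\pm}$ be the limit of $\Omega_y$ at $x_f$ from the side $f^\pm$. Then $Dp^0=y$. We claim that
\begin{equation}\label{turn}
\Big|(Gp^0)_w+\int_{\pi_w}\bH_j\cdot dx\Big|\leq|j_e|,\qquad e=e(w).
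\end{equation}
The field $\bH_j$ is smooth away from the edges, so \eqref{grad} extends to each side of an open triangle. Follow $\pi_w$ on its initial side until the distance to the line through $e$ is $r$. Cross the wedge along a helical arc on the cylinder of radius $r$, and finish along $\pi_w$ on its final side. For small $r$ the arc crosses no triangle, so the integral of $-\bH_j$ over this route is $(Gp^0)_w$. On the arc, the contribution of the edges other than $e$ tends to zero with $r$. The field of $e$ is azimuthal and has size at most $|j_e|/(2\pi r)$, so it contributes at most $|j_e|$. Letting $r\to0$ proves \eqref{turn}.

For $e'\in\cE$, define $q^{e'}$ on both sides of $f$ as $\Omega_{T_{e'}}(x_f)$ if $x_f\notin\omega_{e'}$, and as zero otherwise. Then $Dq^{e'}=0$. Consider
\[
(Gq^{e'})_w+\int_{\pi_w}\bH_{\partial T_{e'}}\cdot dx.
\]
This quantity is always $O(1)$ by \eqref{gauss}. The path $\pi_w$ lies in the relative interiors of simplices containing $e(w)$. Hence, if $e(w)$ is not an edge of $\omega_{e'}$, then $\pi_w$ misses $\omega_{e'}$ and the quantity vanishes by \eqref{grad}.

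Set $p:=p^0-\sum_{e'}j_{e'}q^{e'}$. By \eqref{turn} and Lemma \ref{displace}(ii),
\[
|z^0_w|\lesssim\sum_{e':\,e(w)\in\omega_{e'}}|j_{e'}|.
\]
Lemma \ref{displace}(i) now gives $\|z^0\|_*\lesssim\|j\|_*$.
\qed\end{proof}

\section{Preconditioning the discrete curl}\label{secprec}
For arbitrary numbers $\mu_f\geq0$, define a PSD matrix on 2-chains by
\begin{equation}\label{Amu}
A_\mu[y]:=\|\partial y\|_*^2+\sum_f\mu_fy_f^2.
\end{equation}
In particular $A_0\simeq d_1M_1^{-1}d_1^\top$. This section constructs a preconditioner for $A_\mu$.

\subsection{A stable splitting}
Consider the half-open dyadic cubes $Q$ with side lengths $\ell_Q=1,2,4,\dots,\ell_{\max}$, all translated by one vector to be chosen later. Here $\ell_{\max}\simeq Nh_{\max}$ with a sufficiently large constant, so there are $O(\Lambda)$ side lengths. Let
\[
\cE(Q):=\{e\in\cE:m_e\in Q,\ h_e\leq\ell_Q\},
\]
and keep only the cubes with $\cE(Q)\neq\emptyset$. Let $Q(e)$ be the smallest cube with $e\in\cE(Q)$. Its side is less than $2h_e$, so by \eqref{pack} each cube equals $Q(e)$ for $O(1)$ edges $e$.

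Choose a constant $c_1\geq1$ such that every $\pi_w$ with $e(w)\in\cE(Q)$ lies within distance $c_1\ell_Q$ of the center of $Q$. Let $\mathbb B_Q$ be the open ball of radius $8c_1\ell_Q$ about this center. The parent $\hat Q$ of $Q$ satisfies $\mathbb B_Q\subset\mathbb B_{\hat Q}\subset3\mathbb B_Q$, and the balls of the largest cubes contain all $\gamma_e$.

Let $\cN(Q)$ be the set of edges $e\in\cE$ that have an endpoint within distance $c_2\ell_Q$ of the center of $Q$ and that, in (S2), satisfy $h_e\leq c_2\ell_Q$. Since $Q$ contains the midpoint of an edge, Lemma \ref{displace}(iii) lets us choose the constant $c_2$ so that
\begin{equation}\label{neigh}
\cE(Q)\cup\{e:\gamma_e\cap3\mathbb B_Q\neq\emptyset\}\subset\cN(Q).
\end{equation}
Each edge lies in $O(1)$ of the sets $\cN(Q)$ for each side length.

We introduce two families of spaces of functions on the wedges.
\begin{itemize}
\item For a cube $Q$, let $\sigma_Q:=|\cN(Q)|^{1/3}$. The space $U_Q$ consists of the functions equal to $\int_{\pi_w}\bm P\cdot dx$ if $e(w)\in\cE(Q)$ and to zero otherwise, where $\bm P$ is a polynomial vector field of degree at most $q:=\lceil\log_2N\rceil$.
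\item For $e\in\cE$, let $\sigma_e:=|\cN(Q(e))|^{1/2}$. The space $U_e$ consists of the functions that are supported on the wedges at $e$ and have sum zero.
\end{itemize}
We call the cubes and edges \emph{blocks} and index them by $\beta$. The paths $\pi_w$ at any one edge add up to the zero chain. Therefore
\begin{equation}\label{zerosum}
\sum_{e(w)=e}z_w=0,\quad\forall z\in U_\beta,\ \forall e\in\cE.
\end{equation}

\begin{theorem}\label{splitting}
For every 2-chain $y$ there exist $p$, $\tilde z$ and $z_\beta\in U_\beta$ such that
\begin{gather}
Dp=y,\qquad Gp=\tilde z+\sum_\beta z_\beta,\label{split1}\\
\|\tilde z\|_*^2+\sum_\beta\sigma_\beta^{-2}\|z_\beta\|_*^2\lesssim\Lambda^2\|\partial y\|_*^2.\label{split2}
\end{gather}
Conversely, \eqref{split1} implies $\|\partial y\|_*\lesssim\|\tilde z\|_*$.
\end{theorem}
\begin{proof}
The converse follows from \eqref{circ} and \eqref{zerosum}, because there are $O(1)$ wedges at each edge.

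Given $y$, take $j$, $\gamma$, $p$ and $z^0$ from Lemma \ref{potential}. Let $\bH^e$ be the field of the part of $\gamma$ in $\mathbb B_{Q(e)}$. Let $\bH^Q$ be the field of the part in $\mathbb B_{\hat Q}\setminus\mathbb B_Q$, with $\bH^Q=0$ for the largest cubes. For each $e\in\cE$ we have
\begin{equation}\label{tele}
\bH_\gamma=\bH^e+\sum_{Q:\,e\in\cE(Q)}\bH^Q.
\end{equation}
Put $\|j\|_Q^2:=\sum_{e\in\cN(Q)}h_e^{-\vartheta}j_e^2$, so that
\begin{equation}\label{overlap}
\sum_Q\|j\|_Q^2\lesssim\Lambda\|j\|_*^2.
\end{equation}
For a fixed cube of side $\ell$, write $t_e:=\min(1,h_e/\ell)$. On $\cN(Q)$ we have $h_e^\vartheta\simeq(\ell t_e)^\vartheta$. By \eqref{pack} and H\"older's inequality,
\begin{equation}\label{holder}
\sum_{e\in\cN(Q)}t_e^a\lesssim|\cN(Q)|^{1-a/3},\qquad a=1,2,3.
\end{equation}

\emph{Near field.} Let $z_e$ have the values $-\int_{\pi_w}\bH^e\cdot dx$ on the wedges at $e$, and zero elsewhere. These values have sum zero, so $z_e\in U_e$. With $Q=Q(e)$, it follows from \eqref{gauss} and \eqref{neigh} that each value is at most a constant times
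\[
\sum_{e'\in\cN(Q)}|j_{e'}|\lesssim\ell^{\vartheta/2}|\cN(Q)|^{1/2}\|j\|_Q.
\]
Since $\ell\simeq h_e$, we obtain
\begin{equation}\label{near}
\|z_e\|_*\lesssim\sigma_e\|j\|_{Q(e)}.
\end{equation}

\emph{Far field.} The part of $\gamma_e$ in $3\mathbb B_Q$ has length $O(\ell t_e)$. The components of $\bH^Q$ are harmonic in $\mathbb B_Q$, and on $\frac12\mathbb B_Q$ they are bounded by a constant times
\[
\nu_Q:=\ell^{-1}\sum_{e\in\cN(Q)}t_e|j_e|.
\]
Let $\bm P^Q$ be the Taylor polynomial of $\bH^Q$ of degree $q$ at the center of $Q$. By the expansion in spherical harmonics, the homogeneous term of degree $i$ is $O((2i+1)4^{-i}\nu_Q)$ on the closure of $\frac18\mathbb B_Q$. On that ball,
\[
|\bm P^Q|\lesssim\nu_Q,\qquad|\bH^Q-\bm P^Q|\lesssim2^{-q}\nu_Q.
\]
On the wedges at edges of $\cE(Q)$, let $z_Q$ and $r_Q$ be the integrals over $\pi_w$ of $-\bm P^Q$ and $\bm P^Q-\bH^Q$, respectively. Extend both by zero, so that $z_Q\in U_Q$. The path $\pi_w$ has length $O(\ell t_{e(w)})$. The Cauchy--Schwarz inequality and \eqref{holder} give
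\begin{equation}\label{far}
\begin{aligned}
\|z_Q\|_*^2+4^q\|r_Q\|_*^2
&\lesssim\sum_{e\in\cE(Q)}h_e^{-\vartheta}(\ell t_e\nu_Q)^2\\
&\lesssim\Big(\sum_{e\in\cN(Q)}t_e^{2-\vartheta}\Big)\Big(\sum_{e\in\cN(Q)}t_e^{2+\vartheta}\Big)\|j\|_Q^2
\lesssim\sigma_Q^2\|j\|_Q^2.
\end{aligned}
\end{equation}

By \eqref{tele}, the identity \eqref{split1} holds with $\tilde z:=z^0+\sum_Qr_Q$. We have $\sigma_Q\leq2^q$, and each wedge lies in the supports of $O(\Lambda)$ of the $r_Q$. Hence $\|\sum_Qr_Q\|_*^2\lesssim\Lambda\sum_Q\|j\|_Q^2$. Together with \eqref{overlap}, \eqref{near} and \eqref{far}, this proves \eqref{split2}.
\qed\end{proof}

\subsection{A W-cycle for coupled graph Laplacians}
The auxiliary problem suggested by Theorem \ref{splitting} has the following algebraic form. Consider a multigraph with $m$ edges, arbitrary positive weights and degrees between one and four. Let $B$ be its incidence matrix with rows scaled by the square roots of the weights, so that $L=B^\top B$ is its Laplacian.

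Let $(E_\beta)$ be a finite family of edge sets, any two of which are nested or disjoint. Let $\partial E_\beta$ be the set of vertices incident both to an edge in $E_\beta$ and to an edge outside it. Let $\Phi_\beta$ be a matrix with rows indexed by the edges, vanishing outside $E_\beta$, and assume $\max(1,\|\Phi_\beta\|)\leq\sigma_\beta$. Writing $\Phi a=\sum_\beta\Phi_\beta a_\beta$, we set
\begin{equation}\label{aux}
\mathcal A[p]:=\min_a\big(|a|^2+|Bp-\Phi a|^2\big),\qquad
m^*:=m+\sum_\beta\sigma_\beta\big(1+|\partial E_\beta|\big).
\end{equation}
Finally, let $\lambda\geq1+\log_2m^*$ be such that each $\Phi_\beta$ has at most $\lambda$ columns and each edge lies in $E_\beta$ for at most $\lambda$ indices $\beta$. Then
\begin{equation}\label{phinorm}
|\Phi a|^2\leq\lambda\sum_\beta\sigma_\beta^2|a_\beta|^2,\qquad\|\Phi\|\leq2^{O(\lambda)}.
\end{equation}

Let $n:=1+\lfloor\log_2\max_\beta\sigma_\beta\rfloor\leq\lambda$ and $\delta:=1/(6\lambda)$. For $0\leq i\leq n$, let $\Phi^{(i)}$ consist of the blocks with $\sigma_\beta\geq2^i$, and define
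\[
K_i[a]:=\min_p|Bp-\Phi^{(i)}a|^2.
\]
Thus $\Phi^{(0)}=\Phi$, and $\Phi^{(n)}$ has no columns. We use Lemma \ref{lap} with $\xi=2^{-C\lambda}$ for a large constant $C$, so that all calls below succeed with probability at least $1-2^{-\lambda}$.

\begin{lemma}[Compression]\label{compress}
For $0\leq i<n$, one can construct in $m^*\lambda^{O(1)}$ operations a PSD operator $\widetilde K_i$ with $I+\widetilde K_i\approx_\delta I+K_i$ that can be applied in $2^{-i}m^*\lambda^{O(1)}$ operations.
\end{lemma}
\begin{proof}
Call $\beta$ heavy if $\sigma_\beta\geq2^i$. We have $2^i\leq m^*$ and
\[
\sum_{\beta\text{ heavy}}(1+|\partial E_\beta|)\leq2^{-i}m^*.
\]
Group the edges into \emph{cells} according to the set of heavy blocks containing them. Since the sets are nested or disjoint, there are at most $1+2^{-i}m^*$ cells. Let $\Gamma$ be the set of vertices incident to more than one cell. Each of them lies in $\partial E_\beta$ for a heavy $\beta$ and is incident to at most four cells. If $\Gamma_P$ is the part of $\Gamma$ incident to the cell $P$, then
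\begin{equation}\label{terminals}
\sum_P|\Gamma_P|\leq4\cdot2^{-i}m^*.
\end{equation}

Let $B_P$ and $\Phi_P$ be the rows of $B$ and $\Phi^{(i)}$ in $P$. At most $\lambda^2$ columns of $\Phi_P$ are nonzero. Solving a Laplace equation on $P$ for each of them by Lemma \ref{lap}(a), we compute a matrix $X_P$, zero in the other columns, such that the errors $W_P:=B_PX_P-B_PB_P^+\Phi_P$ satisfy
\[
\sum_P|W_Pa|^2\leq(\delta/20)^2|a|^2.
\]
By \eqref{phinorm}, accuracy $\eta=2^{-O(\lambda)}$ suffices. Put $R_P:=\Phi_P-B_PX_P$. The columns of $R_P+W_P$ are orthogonal to $R(B_P)$, so
\[
|B_Pp-\Phi_Pa|^2=|B_P(p-X_Pa)+W_Pa|^2+|R_Pa+W_Pa|^2.
\]
Dropping both terms $W_Pa$ changes the square root of the sum over $P$ by at most $\sqrt2\,\delta|a|/20$. Therefore $I+K'\approx_{\delta/3}I+K_i$, where
\[
K'[a]:=\min_p\sum_P\big(|B_P(p-X_Pa)|^2+|R_Pa|^2\big).
\]

Every vertex outside $\Gamma$ belongs to a single cell. Minimizing over these vertices turns the first term into the Schur complement of $B_P^\top B_P$ on $\Gamma_P$, evaluated at $(p-X_Pa)|_{\Gamma_P}$. Replace it by the Laplacian $B_P'^\top B_P'$ of Lemma \ref{lap}(b), with accuracy $\delta/3$. Stack the matrices $B_P'$ into $B'$ and the matrices $B_P'X_P|_{\Gamma_P}$ into $\Phi'$. We obtain $K''\approx_{\delta/3}K'$ with
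\[
K''=\sum_PR_P^\top R_P+\Phi'^\top\big(I-B'(B'^\top B')^+B'^\top\big)\Phi'.
\]
By \eqref{terminals}, $B'$ is the weighted incidence matrix of a multigraph on $\Gamma$ with $2^{-i}m^*\lambda^{O(1)}$ edges. Each row of $\Phi'$ has at most $\lambda^2$ nonzero entries, and each precomputed matrix $R_P^\top R_P$ has at most $\lambda^4$.

Define $\widetilde K_i$ by replacing $(B'^\top B')^+$ in $K''$ with the matrix $Z$ of Lemma \ref{lap}(a). Then $0\leq\widetilde K_i-K''\leq\eta\|\Phi'\|^2I$. Moreover
\[
|\Phi'a|^2\leq2\sum_P|B_PX_Pa|^2\leq2(\|\Phi\|+1)^2|a|^2.
\]
Hence $\eta=2^{-O(\lambda)}$ gives $I+\widetilde K_i\approx_{\delta/3}I+K''$, and the lemma follows.
\qed\end{proof}

\begin{theorem}\label{wcycle}
With probability at least $1-2^{-\lambda}$, one can construct in $m^*\lambda^{O(1)}$ operations a $\lambda^{O(1)}$-preconditioner $Y$ for $\mathcal A$. It can be applied in $m^*\lambda^{O(1)}$ operations, and $\|Y\|\leq2^{O(\lambda)}\|L^+\|$.
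\end{theorem}
\begin{proof}
We first precondition $S:=I+K_0$. Let $\theta_i:=4^i\cdot16\lambda/\delta^2$ and
\[
S_i:=\theta_iI+K_i,\qquad\widetilde S_i:=\theta_iI+\widetilde K_i\approx_\delta S_i.
\]
At level $n$ these matrices are empty. Split a vector at level $i<n$ as $a=(a',a'')$, where $a'$ belongs to the blocks with $\sigma_\beta<2^{i+1}$. By \eqref{phinorm},
\[
\big|K_i[a]^{1/2}-K_{i+1}[a'']^{1/2}\big|\leq\lambda^{1/2}2^{i+1}|a'|=\frac\delta4\theta_{i+1}^{1/2}|a'|.
\]
It follows that $\theta_{i+1}I+K_i\approx_\delta\diag(\theta_{i+1}I,S_{i+1})$. Since $S_i\leq\theta_{i+1}I+K_i\leq4S_i$, we get
\begin{equation}\label{twolevel}
e^{-3\delta}\widetilde S_i\leq\diag(\theta_{i+1}I,\widetilde S_{i+1})\leq4e^{3\delta}\widetilde S_i.
\end{equation}

Starting with $\kappa_n=1$, we construct symmetric operators $Z_i$ such that
\begin{equation}\label{induct}
\widetilde S_i^{-1}\leq Z_i\leq\kappa_i\widetilde S_i^{-1}.
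\end{equation}
Given $Z_{i+1}$, set $t:=4e^{6\delta}\kappa_{i+1}$ and
\[
V:=4e^{3\delta}\diag(\theta_{i+1}^{-1}I,Z_{i+1}),\qquad
Z_i:=t^{-1}\big((t+1)V-V\widetilde S_iV\big).
\]
By \eqref{twolevel}, the spectrum of $V\widetilde S_i$ lies in $[1,t]$. On this interval,
\[
1\leq\frac{x(t+1-x)}t\leq\frac{(t+1)^2}{4t}\leq\frac t4+1.
\]
Thus \eqref{induct} holds with $\kappa_i=e^{6\delta}\kappa_{i+1}+1$. Because $6\delta n\leq1$, we have $\kappa_0\leq3(n+1)$. As $S\leq S_0\leq\theta_0S$, the operator $Z_0$ is a $\lambda^{O(1)}$-preconditioner for $S$.

One application of $Z_i$ uses $Z_{i+1}$ twice, $\widetilde K_i$ once, and $O(1)$ operations on vectors of length at most $2^{-i}m^*\lambda$. Level $i$ is therefore visited $2^i$ times. By Lemma \ref{compress}, applying $Z_0$ costs $m^*\lambda^{O(1)}$ operations.

It remains to recover $p$. Take $Z$ for $L$ from Lemma \ref{lap}(a), with $\eta=2^{-O(\lambda)}$ so small that $X:=ZB^\top\Phi$ satisfies $\|BX-BB^+\Phi\|\leq1/2$. For $p=p'+Xa$, orthogonality gives
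\[
|a|^2+|Bp-\Phi a|^2=S[a]+|Bp'+(BX-BB^+\Phi)a|^2.
\]
The right-hand side is within a factor $4$ of $S[a]+L[p']$. By Lemma \ref{FSP} with $\pi(a,p')=p'+Xa$, the operator $Y:=Z+XZ_0X^\top$ is a $\lambda^{O(1)}$-preconditioner for $\mathcal A$. The bound on $\|Y\|$ follows from $\|X\|^2\leq\|L^+\|\,\|\Phi\|^2$ and $\|Z_0\|\leq\kappa_0$.
\qed\end{proof}

\subsection{The preconditioner}
\begin{theorem}\label{prec}
Assume (S1), (S2) or (S3), and let $\mu_f\geq0$ be arbitrary. With probability at least $1-1/(2N)$, one can construct in $\tO(N)$ operations an $\tO(1)$-preconditioner for $A_\mu$ that can be applied in $\tO(N)$ operations. For $\mu=0$ its norm is at most $2^{O(\Lambda)}$.
\end{theorem}
\begin{proof}
Give each wedge $w$ of $\Sigma$ the weight $h_{e(w)}^{-\vartheta}$ and assign it to the edge $e(w)$. If $\mu_f>0$, add a graph edge of weight $\mu_f$ between $f^+$ and $f^-$, and assign it to any edge of $f$. All degrees are at most four. Let $E_e$ be the set of graph edges assigned to $e$, and let $E_Q:=\bigcup_{e\in\cE(Q)}E_e$. These sets are nested or disjoint.

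To form $\Phi_\beta$, take a $\|\bullet\|_*$-orthonormal basis of $U_\beta$, multiply row $w$ by $\sigma_\beta h_{e(w)}^{-\vartheta/2}$, and use zero rows for the added edges. Then $\|\Phi_\beta\|\leq\sigma_\beta$ and
\[
\mathcal A[p]=\min_{z_\beta\in U_\beta}\Big(\sum_\beta\sigma_\beta^{-2}\|z_\beta\|_*^2+\Big\|Gp-\sum_\beta z_\beta\Big\|_*^2\Big)+\sum_f\mu_f(Dp)_f^2.
\]
Each block has $O(\Lambda^3)$ columns, and each graph edge lies in $O(\Lambda)$ blocks. All these data are computed in $\tO(N)$ operations by sorting and Gram--Schmidt orthogonalization.

We claim that $m^*$ has expectation $O(\Lambda N)$ when the translation of the cubes is uniform in $[0,\ell_{\max})^3$. We have $m\lesssim N$ and $|\partial E_e|\lesssim1$. Hence all terms of $m^*$ other than $\sum_Q\sigma_Q|\partial E_Q|$ add up to at most a constant times $N+\sum_Q|\cN(Q)|\lesssim\Lambda N$.

Fix a side length $\ell$. A side of $f$ belongs to $\partial E_Q$ only if $f$ has edges $e\in\cE(Q)$ and $e'\notin\cE(Q)$. Fix two edges $e,e'$ of a triangle with $h_e\leq\ell$, and let $Q$ be the cube of side $\ell$ containing $m_e$. If $e'\notin\cE(Q)$, then either $h_e\simeq h_{e'}>\ell$, or the grid separates $m_e$ from $m_{e'}$. In both cases the probability is $O(h_e/\ell)$.

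For an untranslated grid cube $Q_0$ of side $\ell$, let $n(Q_0)$ count the edges with an endpoint within distance $(c_2+2)\ell$ of its center. If $m_e\in Q_0$, then $|\cN(Q)|\leq n(Q_0)$ for every translation. By \eqref{pack} and H\"older's inequality,
\[
\mathbb E\sum_{\ell_Q=\ell}\sigma_Q|\partial E_Q|
\lesssim\sum_{Q_0}n(Q_0)^{1/3}\sum_{\substack{m_e\in Q_0\\h_e\leq\ell}}\frac{h_e}\ell
\lesssim\sum_{Q_0}n(Q_0)^{1/3}n(Q_0)^{2/3}\lesssim N.
\]
Summing over $\ell$ proves the claim.

We try $O(\log N)$ translations and keep the one with the smallest $m^*$. By Markov's inequality, $m^*\lesssim\Lambda N$ with probability at least $1-1/(4N)$. Theorem \ref{wcycle} applies with $\lambda\simeq\Lambda^3$ and $2^\lambda\geq4N$, and yields $Y$. By Theorem \ref{splitting}, the assumptions of Lemma \ref{FSP} hold with $A=A_\mu$, $\bar A=\mathcal A$, $\pi=D$ and $c\lesssim\Lambda^2$. Thus $DYD^\top$ is the required preconditioner. For $\mu=0$ all graph weights lie in $[2^{-\Lambda},1]$, so $\|L^+\|\leq2^{O(\Lambda)}$.
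\qed\end{proof}

As a first consequence, the H(curl) model problem of \cite{HX,Li} can be preconditioned independently of the domain.

\begin{corollary}
Assume (S2). Let $c>0$, let $\alpha>0$ be constant on each tetrahedron, and put $\chi:=2+\max\alpha/(ch_{\min}^2)$. With probability at least $1-1/N$, one can construct an $O(1)$-preconditioner for the edge element matrix of
\[
(\alpha\nabla\times\bm u,\nabla\times\bm v)+c(\bm u,\bm v)
\]
with natural boundary conditions. Setup and application take $\tO(N\log\chi)$ operations.
\end{corollary}
\begin{proof}
By an elementwise comparison, the matrix is equivalent to $A:=d_1^\top W_\alpha d_1+cW$, where $W=\diag(h_e)$ and $W_\alpha$ is the diagonal of the $\alpha$-weighted face mass matrix. With $\diag(\mu)=cW_\alpha^{-1}$, the Woodbury identity reads
\[
cA^{-1}=W^{-1}-W^{-1}d_1^\top A_\mu^{-1}d_1W^{-1}.
\]
Theorem \ref{prec} and $\tO(\log\chi)$ Richardson steps give $Z$ with $(1-\chi^{-1})A_\mu^{-1}\leq Z\leq A_\mu^{-1}$. Substituting $Z$ increases the right-hand side by a PSD matrix bounded by $\chi^{-1}W^{-1}$. This is $\lesssim cA^{-1}$, because $A\lesssim\chi cW$.
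\qed\end{proof}

\section{Computation of harmonic vector fields}\label{secharm}
We call a matrix \emph{fast} if its norm is at most $2^{O(\Lambda)}$ and, for each $0<\varepsilon\leq1/2$, some matrix within distance $\varepsilon$ of it can be applied, together with its transpose, in $\tO(N\log(1/\varepsilon))$ operations. Transposes, sums and products of boundedly many fast matrices are fast. Let $\Pi_U$ denote the Euclidean orthogonal projection onto a subspace $U$.

\begin{lemma}\label{pinv}
Let $F$ have $O(N)$ rows, columns and nonzero entries. Let $Y$ be an $\tO(1)$-preconditioner for $F^\top F$ that can be applied in $\tO(N)$ operations, and assume $\|F\|+\|Y\|\leq2^{O(\Lambda)}$. Then $\Pi_{R(F)}$ is fast. If $\Pi_{\ker F}$ is also fast, then so is $F^+$.
\end{lemma}
\begin{proof}
Let $\kappa=\tO(1)$ be the constant of the preconditioner, and set $S:=\kappa^{-1}FYF^\top$. Then $\kappa^{-2}\Pi_{R(F)}\leq S\leq\Pi_{R(F)}$. For some $n=O(\kappa^2\log(\kappa/\varepsilon))$, the matrices
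\[
I-(I-S)^n\qquad\text{and}\qquad\big(I-(I-S)^n\big)\sum_{i<n}(I-S)^i
\]
are within $\varepsilon$ of $\Pi_{R(F)}$ and $S^+$, respectively. So both of these are fast. Finally,
\[
F^+=F^+SS^+=\kappa^{-1}(I-\Pi_{\ker F})YF^\top S^+,
\]
which proves the second assertion.
\qed\end{proof}

\begin{proof}[of Theorem \ref{main}]
Let $W_k:=\diag(M_k)$ and $F_k:=W_{k+1}^{1/2}d_kW_k^{-1/2}$. The entries of $W_k^{\pm1}$ are at most $2^{O(\Lambda)}$. We show that each $F_k^+$ is fast.

The matrix $F_0^\top F_0$ is a diagonally scaled graph Laplacian, and $\ker F_0$ is spanned by $W_0^{1/2}\bm1$. Lemmas \ref{lap}(a) and \ref{pinv} apply.

Orient the tetrahedra positively. Then $F_2F_2^\top$ is a diagonally scaled Laplacian of the dual graph, grounded at one exterior vertex, and $\ker F_2^\top=\{0\}$. The same lemmas apply to $F_2^\top$.

For $F_1^\top$ we have $F_1F_1^\top\simeq W_2^{1/2}A_0W_2^{1/2}$, and Theorem \ref{prec} supplies the preconditioner. As in \cite{CFMNPW}, the kernel is described by a graph. By Theorem \ref{splitting}, $\partial y=0$ holds exactly when $y=Dp$ with $Gp=0$. Hence $\ker\partial=R(D_0)$, where $D_0$ is the incidence matrix of the multigraph whose vertices are the components of $\Sigma$ and in which each triangle joins the components of its two sides. Thus $\ker F_1^\top=R(W_2^{-1/2}D_0)$. The projection onto this space is fast by Lemmas \ref{lap}(a) and \ref{pinv}. Therefore $F_1^+$ is fast.

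In (S1) and (S3), $F_k$ is the matrix of $d_k$ in orthonormal coordinates. In these coordinates the three projections of \eqref{hodge} are
\begin{equation}\label{proj}
F_{k-1}F_{k-1}^+,\qquad I-F_{k-1}F_{k-1}^+-F_k^+F_k,\qquad F_k^+F_k,
\end{equation}
and $F_kF_{k-1}=0$ gives
\begin{equation}\label{inverse}
\Delta_k^+=(F_{k-1}^+)^\top F_{k-1}^++F_k^+(F_k^+)^\top.
\end{equation}
All these matrices are fast, which proves (a). If $g\perp\mathcal H^k$, then $\|g\|\leq2^{O(\Lambda)}\|\Delta_k^+g\|$. Approximating \eqref{inverse} within $\varepsilon2^{-O(\Lambda)}$ proves (b).

In (S2), set $J_k:=(W_k^{-1/2}M_kW_k^{-1/2})^{1/2}$. Its square is sparse and has spectrum $\simeq1$, so $J_k^{\pm1}$ are fast by polynomial approximation. In orthonormal coordinates, $d_k$ is now $\widehat F_k:=J_{k+1}F_kJ_k^{-1}$. The fast matrices
\[
J_{k+1}\Pi_{R(F_k)}J_{k+1}\qquad\text{and}\qquad J_k^{-1}\Pi_{R(F_k^\top)}J_k^{-1}
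\]
have ranges $R(\widehat F_k)$ and $R(\widehat F_k^\top)$, and their nonzero eigenvalues are $\simeq1$. The first polynomial in the proof of Lemma \ref{pinv}, with degree $O(\log(1/\varepsilon))$, therefore gives the projections onto these ranges. Since $J_kF_k^+J_{k+1}^{-1}$ is a generalized inverse of $\widehat F_k$,
\[
\widehat F_k^+=\Pi_{R(\widehat F_k^\top)}\,J_kF_k^+J_{k+1}^{-1}\,\Pi_{R(\widehat F_k)}.
\]
We conclude from \eqref{proj} and \eqref{inverse} with $\widehat F_k$ in place of $F_k$, at the price of one more factor $\log(1/\varepsilon)$.

The only random steps are Theorem \ref{prec} and three uses of Lemma \ref{lap}(a). Taking $\xi=1/(6N)$ in the latter gives the stated probability.
\qed\end{proof}

The harmonic parts of $b_1$ independent Gaussian cochains form a basis of $\mathcal H^1$ almost surely. By Theorem \ref{main} they can be computed with inverse polynomial accuracy in $\tO(b_1N)$ operations, which is the size of the output up to logarithms.

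\section{Hypersurfaces in four dimensions}\label{sechyper}
The preconditioners in \cite{Li} are also proposed for closed hypersurfaces in $\R^4$. We show that a bound independent of the hypersurface would be a result about general linear systems. Linear equations were encoded in 2-complexes by Ding, Kyng, Probst Gutenberg and Zhang \cite{DKPZ}; see also \cite{Aug} for a universality result for Maxwell's equations. We adapt the idea of \cite{DKPZ} to closed manifolds with uniform meshes.

A \emph{lattice hypersurface} is a closed 3-manifold in $\R^4$ that is a union of 3-cubes of a cubic lattice. Each cube is divided into six tetrahedra by the Kuhn triangulation, and all simplices have weight one.

\begin{theorem}\label{hard}
Let $a\geq1$. Suppose that on every lattice hypersurface with $N$ simplices, the harmonic part of a 1-cochain $g$ can be computed with error $\varepsilon|g|$ in $N^a\log^{O(1)}(N/\varepsilon)$ operations. Then every nonsingular integer $n\times n$ system $Ax=b$ with $\|A\|+\|A^{-1}\|+|b|\leq n^{O(1)}$ can be solved with error $\varepsilon$ in $n^{2a}\log^{O(1)}(n/\varepsilon)$ operations.
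\end{theorem}
\begin{proof}
Let $\Theta\subset\R^2$ be the union of the boundaries of two adjacent unit squares. It contains the two positively oriented square boundaries $o_1$, $o_2$ and the outer cycle $o_3=o_1+o_2$. A \emph{circuit} is a finite subgraph of the grid $\mathbb Z^2$ in which every edge has a type in $\{1,2,3\}$, and in which either square may be declared \emph{filled} at each vertex. A \emph{state} assigns to each vertex three numbers $s_1$, $s_2$ and $s_3=s_1+s_2$. It must satisfy $s_i=0$ where square $i$ is filled, and $s_i$ must agree at the two ends of every edge of type $i$.

Edges of one type copy a value. Paths of types 1 and 2 may cross at a vertex. Three edges of different types at a vertex add or subtract. Filling a square imposes the value zero, and it also lets a value change its type. We build an $n\times(n+1)$ array in which the columns carry variables $x_1,\dots,x_n,t$ and the rows accumulate the entries of $Ax-tb$, which are then set to zero. Each multiplication takes $O(\log n)$ doublings and additions. The circuit has $n^2\log^{O(1)}n$ vertices, and every state satisfies $Ax=tb$. Moreover, there is a state with $t=1$ and all values bounded by $n^{O(1)}$.

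Define a cubical 2-complex $\mathcal X\subset\R^2\times\R^2$ by placing $\Theta$ and the filled squares over each vertex of the circuit, and the cylinder on $o_i$ over each edge of type $i$. The equations for a state are relations in $H_1(\mathcal X)$ between the cycles $\{z\}\times o_i$. Conversely, each state gives the periods of a cocycle on $\mathcal X$ with comparable maximum norm. To see this, choose a cochain with the given periods on each copy of $\Theta$. On each cylinder the two end cochains have the same period, so they differ by a coboundary, which supplies the values on the remaining edges.

Let $U$ be the closed $\frac13$-neighborhood of $\mathcal X$ in the maximum norm, and let $U'$ be the closure of its complement. Since $U$ is a regular neighborhood, $\mathcal M:=U\cap U'$ is a lattice hypersurface for $\frac13\mathbb Z^4$. It has $N=n^2\log^{O(1)}n$ simplices.

For a vertex $z$ of the circuit, the column $(z+[\frac13,\frac23]^2)\times\R^2$ lies in $U'$. Hence the cycle $\{z+(\frac13,\frac13)\}\times o_i$ lies in $\mathcal M$, bounds in $U'$, and is homologous in $U$ to $\{z\}\times o_i$. By the Mayer--Vietoris sequence, $H_1(\mathcal M)\to H_1(U)\oplus H_1(U')$ is injective. The periods of any cocycle $u$ on $\mathcal M$ over these cycles therefore form a state. In particular,
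\[
Ax(u)=t(u)\,b.
\]
Collapsing each interval $[i-\frac13,i+\frac13]$ to the integer $i$ in every coordinate, and stretching the intervals between them, defines a cellular map $U\to\mathcal X$. Pulling back by this map and extending to the diagonals of the triangulation gives a cocycle $u_0$ on $\mathcal M$ with $t(u_0)=1$ and $|u_0|\leq n^{O(1)}$.

Let $g$ be the coefficient vector of the cycle whose period is $t$. It has norm $O(1)$ and is orthogonal to all coboundaries. Its harmonic part $u$ is thus its projection onto the cocycles. We obtain $t(u)=|u|^2$ and $1=g^\top u_0=u^\top u_0$, so $t(u)\geq n^{-O(1)}$. Consequently $A^{-1}b=x(u)/t(u)$, and an approximation of $u$ with error $\varepsilon n^{-O(1)}$ determines this quotient with error $\varepsilon$.
\qed\end{proof}

\begin{thebibliography}{99}
\bibitem{ABGV} Alonso Rodr\'iguez, A., Bertolazzi, E., Ghiloni, R., Valli, A.: Construction of a finite element basis of the first de Rham cohomology group and numerical solution of 3D magnetostatic problems. SIAM J. Numer. Anal. \textbf{51}, 2380--2402 (2013)
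\bibitem{AFW} Arnold, D.N., Falk, R.S., Winther, R.: Finite element exterior calculus, homological techniques, and applications. Acta Numer. \textbf{15}, 1--155 (2006)
\bibitem{Aug} Augenstein, Y.: Maxwell's equations are universal for sparse linear algebra. arXiv:2610.38913 (2026)
\bibitem{AV} Axelsson, O., Vassilevski, P.S.: Algebraic multilevel preconditioning methods I. Numer. Math. \textbf{56}, 157--177 (1989)
\bibitem{BMNW} Black, M., Maxwell, W., Nayyeri, A., Winkelman, E.: Computational topology in a collapsing universe: Laplacians, homology, cohomology. In: Proc. SODA (2022)
\bibitem{BN} Black, M., Nayyeri, A.: Hodge decomposition and general Laplacian solvers for embedded simplicial complexes. In: Proc. ICALP (2022). arXiv:2205.02134
\bibitem{BDNT} Bootland, N., Dolean, V., Nataf, F., Tournier, P.-H.: A robust and adaptive GenEO-type domain decomposition preconditioner for H(curl) problems in three-dimensional general topologies. arXiv:2311.18783 (2023)
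\bibitem{CGHU} Claeys, X., Giacomel, L., Hiptmair, R., Urz\'ua-Torres, C.: Quotient-space boundary element methods for scattering at complex screens. BIT \textbf{61}, 1193--1221 (2021)
\bibitem{CFMNPW} Cohen, M.B., Fasy, B.T., Miller, G.L., Nayyeri, A., Peng, R., Walkington, N.: Solving 1-Laplacians in nearly linear time: collapsing and expanding a topological ball. In: Proc. SODA (2014)
\bibitem{DKPZ} Ding, M., Kyng, R., Probst Gutenberg, M., Zhang, P.: Hardness results for Laplacians of simplicial complexes via sparse-linear equation complete gadgets. In: Proc. ICALP (2022). arXiv:2202.05011
\bibitem{DZ} Ding, M., Zhang, P.: Efficient 1-Laplacian solvers for well-shaped simplicial complexes: beyond Betti numbers and collapsing sequences. In: Proc. ESA (2023). arXiv:2302.06499
\bibitem{DGG} Dong, S., Gao, Y., Goranci, G., Lee, Y.T., Peng, R., Sachdeva, S., Ye, G.: Nested dissection meets IPMs: planar min-cost flow in nearly-linear time. In: Proc. SODA (2022)
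\bibitem{DKPRS} Durfee, D., Kyng, R., Peebles, J., Rao, A.B., Sachdeva, S.: Sampling random spanning trees faster than matrix multiplication. In: Proc. STOC (2017). arXiv:1611.07451
\bibitem{GR} Greengard, L., Rokhlin, V.: A fast algorithm for particle simulations. J. Comput. Phys. \textbf{73}, 325--348 (1987)
\bibitem{HX} Hiptmair, R., Xu, J.: Nodal auxiliary space preconditioning in H(curl) and H(div) spaces. SIAM J. Numer. Anal. \textbf{45}, 2483--2509 (2007)
\bibitem{KPSZ} Kyng, R., Peng, R., Schwieterman, R., Zhang, P.: Incomplete nested dissection. In: Proc. STOC (2018). arXiv:1805.09442
\bibitem{KS} Kyng, R., Sachdeva, S.: Approximate Gaussian elimination for Laplacians: fast, sparse, and simple. In: Proc. FOCS (2016)
\bibitem{Lan} Lan, G.: Gradient sliding for composite optimization. Math. Program. \textbf{159}, 201--235 (2016)
\bibitem{Li} Li, Y.: Nodal auxiliary space preconditioning for the surface de Rham complex. arXiv:2107.07978 (2021)
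\bibitem{MTTV} Miller, G.L., Teng, S.-H., Thurston, W., Vavasis, S.A.: Geometric separators for finite-element meshes. SIAM J. Sci. Comput. \textbf{19}, 364--386 (1998)
\bibitem{Nep} Nepomnyaschikh, S.V.: Decomposition and fictitious domains methods for elliptic boundary value problems. In: Fifth International Symposium on Domain Decomposition Methods for Partial Differential Equations, pp. 62--72. SIAM (1992)
\bibitem{ST} Spielman, D.A., Teng, S.-H.: Nearly linear time algorithms for preconditioning and solving symmetric, diagonally dominant linear systems. SIAM J. Matrix Anal. Appl. \textbf{35}, 835--885 (2014)
\end{thebibliography}

\end{document}
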